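\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{definition}[proposition]{Definition}

\newcommand{\N}{\mathbb{N}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\Norm}[1]{\Big\Vert #1\Big\Vert}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title[Indecomposable or sequentially minimal subspaces]
{Every Banach space has an indecomposable or a sequentially minimal subspace}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every infinite dimensional Banach space contains an
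indecomposable subspace or a subspace with a sequentially minimal
unconditional basis. The main step is that a space with a basis satisfying
Casazza's criterion is saturated with indecomposable subspaces. This applies
to every space which is tight by range, and in particular to Gowers' space
with an unconditional basis.
\end{abstract}
\maketitle

\section{Introduction}

Our purpose is to show that indecomposable spaces occur inside every Banach
space which lacks a weak form of minimality, even when that space has an
unconditional basis. Scalars may be real or complex, and subspaces are closed
and infinite dimensional. A space is \emph{indecomposable} if it is not the
direct sum of two subspaces, and \emph{hereditarily indecomposable} (H.I.) if
all its subspaces are indecomposable. W.T. Gowers and B. Maurey constructed the
first H.I. space in \cite{GM}. By Gowers' dichotomy \cite{G2}, every infinite
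dimensional Banach space contains an H.I. subspace or an unconditional basic
sequence.

H.P. Rosenthal asked whether indecomposability can also be found on the
unconditional side of this dichotomy. S.A. Argyros and A. Manoussakis \cite{AM}
answered him by constructing an indecomposable space in which every subspace
contains an unconditional basic sequence. Later work gave indecomposable spaces
containing a prescribed separable reflexive space \cite{AR}, and an
unconditionally saturated space \cite{MPS} with the scalar-plus-compact
property of \cite{AH}. A reflexive space with the latter property has recently
appeared in \cite{R}. Each of these results rests on a norm designed for the
purpose. They do not say whether a \emph{given} space without H.I. subspaces
has an indecomposable subspace.

We address this question within Gowers' classification program \cite{G3}, as
developed by V. Ferenczi and C. Rosendal \cite{FR1,FR2}. They call a basis
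$(x_n)$ \emph{sequentially minimal} if every block basis of $(x_n)$ has a
further block basis $(z_n)$ such that every subspace of $[x_n]$ contains a
sequence equivalent to a subsequence of $(z_n)$. The usual bases of $c_0$,
$\ell_p$ and Tsirelson's space are examples.

\begin{theorem}\label{A}
Every infinite dimensional Banach space contains an indecomposable subspace or
a subspace with a sequentially minimal unconditional basis.
\end{theorem}

A basis satisfies \emph{Casazza's criterion} if it has no block basis $(x_n)$
such that $(x_{2n-1})$ is equivalent to $(x_{2n})$. Gowers \cite{G1} solved
Banach's hyperplane problem by constructing a space $G_u$ with an unconditional
basis which satisfies this criterion. More generally, the criterion holds for
every basis which is \emph{tight by range}, meaning that no block subspace
embeds into a block subspace with disjoint range. Theorem~\ref{A} is obtained
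by combining the known dichotomies with the next result, whose proof takes up
most of the paper.

\begin{theorem}\label{B}
If a Banach space has a basis satisfying Casazza's criterion, then each of its
subspaces contains an indecomposable subspace with a Schauder basis.
\end{theorem}

Thus spaces answering Rosenthal's question are already present in every
subspace of $G_u$. Besides being unconditionally saturated, they embed into a
space with an unconditional basis. The ones we produce are even complemented in
spaces with an unconditional finite dimensional decomposition. As for the
classification program, the first four dichotomies yield six classes of spaces
such that every space has a subspace in one of them \cite{FR1}. Two classes
consist of H.I. spaces. Two more consist of spaces with an unconditional basis
which is tight by range; see \cite{FR2,MP1} for examples and \cite{MP2} for
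earlier results on operators between their subspaces. By Theorem~\ref{B}, the
spaces in all four of these classes are saturated with indecomposable
subspaces. This fails for the remaining two classes, which contain Tsirelson's
space and $\ell_p$ respectively.

Let us describe the method. No norm is constructed and no coding is used.
Inside a space with an unconditional basis satisfying the criterion we define a
subspace $Y$ with a basis $(y_n)$. The ambient coordinates of $\sum c_ny_n$ are
weighted copies of the numbers $c_n$ and $c_n-c_{n+1}$. The first kind makes
the matrix of each operator on $Y$ vanish asymptotically next to the diagonal.
The second kind makes the diagonal vary slowly, so that the diagonal of a
projection converges to $0$ or to $1$. Linking inequivalent basic sequences by
linear relations in order to restrict operators is the idea behind the
subspaces without unconditional basis of R. Komorowski and
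N. Tomczak-Jaegermann \cite{KT}. Repeating the relations with rapidly
decreasing weights is in the spirit of the nuclear Fr\'echet spaces without
basis of B.S. Mityagin and N.M. Zobin \cite{MZ}. Two more ingredients are
needed here. One is a Ramsey type lemma which extracts enough independence from
mere non-equivalence. The other shows that a projection on $Y$ whose diagonal
tends to zero has finite rank. Its proof borrows the stability argument of the
finite section method for Toeplitz operators (see \cite{BoS}).

\section{Definition of the space $Y$}

We follow \cite{LT} for the theory of bases, and $\N=\{1,2,\ldots\}$. Except in
the proofs of Theorems~\ref{A} and \ref{B} and their corollaries, $X$ denotes a
\emph{complex} Banach space with a normalized $1$-unconditional basis $(e_i)$
satisfying Casazza's criterion. No block basis is equivalent to the unit vector
basis of $c_0$ or $\ell_1$, so $X$ is reflexive by James' theorem. In
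particular, a bounded sequence in $X$ is weakly null if and only if it tends to
zero coordinatewise.

For $x\in X$ and $E\subset\N$ we write $Ex$ for the restriction of $x$ to $E$.
If $E$ is finite we put $\one_E=\sum_{i\in E}e_i$. For a finitely supported
$x$, $\norm{x}_1$ is the sum of the moduli of its coordinates. Given a sign
$\sigma\in\{-1,1\}$, we write $i\prec i'$ if $\sigma i<\sigma i'$. For sets,
$E\prec F$ means that $i\prec i'$ for all $i\in E$ and $i'\in F$.

The next lemma selects the part of the basis on which $Y$ will be built. Its
proof does not depend on the other results and is given at the end of the
paper.

\begin{lemma}\label{ramsey}
After passing to a subsequence of $(e_i)$ and relabeling, there is a sign
$\sigma$ for which the following hold.
\begin{enumerate}
\item[(i)] If $r\le i_1<\dots<i_r$ and $r\le i'_1<\dots<i'_r$, then
$\norm{\sum_{k=1}^r c_ke_{i_k}}\le 2\norm{\sum_{k=1}^r c_ke_{i'_k}}$
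for all scalars $c_k$.
\item[(ii)] Let $p_k\in\N$ and let $u_k,v_k$ be finitely supported vectors with
\[
\supp u_k\prec p_k\prec\supp v_k,\qquad
\min\big(\supp u_k\cup\{p_k\}\cup\supp v_k\big)\to\infty .
\]
Assume that $\#\supp u_k$ and $\norm{u_k}$ are bounded, that
$\norm{v_k}_1\le\delta$ for all $k$, and that
\[
\Norm{\sum_k c_ke_{p_k}}\le C\Norm{\sum_k c_k(u_k+v_k)}
\qquad\text{for all }(c_k)\in c_{00}.
\]
Then $2C\delta\ge1$.
\end{enumerate}
\end{lemma}

We fix this subsequence and this sign, and we replace $X$ by the closed span of
the subsequence.

\medskip
\noindent\textbf{The index set and the vectors $y_n$.}
Choose a sequence $(A_j,\tau_j)_{j\ge0}$, where $A_j\subset\N$ is a residue
class modulo some positive integer and $\tau_j\in\{0,1\}$. We require that
$(A_0,\tau_0)=(\N,0)$ and that every possible pair occurs for infinitely many
$j$. Set
\[
\J=\{(n,j): j\ge0,\ n\in A_j,\ n\ge 2j^2\},\qquad h(n,j)=n+\sigma j^2 .
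\]
We call $j$ the \emph{level} and $h(n,j)$ the \emph{height} of $(n,j)$. Since
$h(n,j)\ge n/2\ge j^2$, heights are positive integers and each is attained
finitely often. Hence there is a bijection $\pi:\J\to\N$ which lists $\J$ in
nondecreasing order of height. For fixed $j$ the number $\pi(n,j)$ increases
with $n$. The pairs $(m,0)$ with $m<h(n,j)$ are listed before $(n,j)$, so
\begin{equation}\label{place}
\pi(n,j)\ge h(n,j)\ge n/2 .
\end{equation}
We identify $\J$ with $\N$ through $\pi$, and we write $e_{n,j}$ and
$e^*_{n,j}$ for $e_{\pi(n,j)}$ and $e^*_{\pi(n,j)}$.

\begin{definition}
The space $Y$ is the closed linear span in $X$ of the finitely supported
vectors
\[
y_n=\sum_{j:\,(n,j)\in\J}\frac{1}{j!}\,e_{n,j}
-\sum_{j:\,(n-1,j)\in\J}\frac{\tau_j}{j!}\,e_{n-1,j},\qquad n\in\N .
\]
For $y\in Y$ and $n\in\N$ we put $y(n)=e^*_{n,0}(y)$.
\end{definition}

We have $y_m(n)=\delta_{mn}$, $|y(n)|\le\norm y$ and $1\le\norm{y_n}\le6$.
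By linearity and continuity,
\begin{equation}\label{coord}
e^*_{n,j}(y)=\frac{y(n)-\tau_j\,y(n+1)}{j!}
\qquad\text{for } y\in Y,\ (n,j)\in\J .
\end{equation}
So a bounded sequence $(a_k)$ in $Y$ is weakly null if and only if
$a_k(n)\to0$ for each $n$. In particular $(y_n)$ is weakly null.

\medskip
\noindent\textbf{Multipliers.}
For a finitely supported real function $\varphi$ on $\N$, define $M_\varphi$
on $Y$ and $D_\varphi$ on $X$ by
\[
M_\varphi y=\sum_n\varphi(n)y(n)y_n,\qquad
D_\varphi e_{n,j}=\varphi(n)e_{n,j}.
\]
Then $\norm{D_\varphi}\le\max|\varphi|$, and \eqref{coord} gives
\begin{equation}\label{error}
M_\varphi y-D_\varphi y=\sum_{(n,j)\in\J}\frac{\tau_j}{j!}
\big(\varphi(n)-\varphi(n+1)\big)\,y(n+1)\,e_{n,j}\qquad(y\in Y).
\end{equation}
For real $t$ and $L>0$, the \emph{ramp} $\theta_{t,L}$ is the function which
equals $1$ on $(-\infty,t]$, equals $0$ on $[t+L,\infty)$, and is affine on
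$[t,t+L]$. We regard it as a function on $\N$.

\begin{lemma}\label{ramp}
The sequence $(y_n)$ is a Schauder basis of $Y$. If $t\ge10$, $1\le L\le t/4$
and $\theta=\theta_{t,L}$, then
$\norm{M_\theta y-D_\theta y}\le 6\norm y/L$ for all $y\in Y$.
\end{lemma}

\begin{proof}
If $\varphi$ is the indicator function of $\{1,\ldots,m\}$, only $n=m$
contributes to \eqref{error}. Hence $\norm{M_\varphi}\le4$, which proves the
first assertion.

The differences $\theta(n)-\theta(n+1)$ have modulus at most $1/L$ and vanish
outside $F=\{n: t-1<n<t+L\}$. We have $\#F\le L+2\le(t-1)/2$. Put
$F_j=\{n\in F:(n,j)\in\J\}$. By \eqref{place} and Lemma~\ref{ramsey}(i),
\[
\Norm{\sum_{n\in F_j}y(n+1)e_{n,j}}
\le2\Norm{\sum_{n\in F_j}y(n+1)e_{n+1,0}}\le2\norm y .
\]
The part of \eqref{error} of level $j$ therefore has norm at most
$2\norm y/(L\,j!)$. Summing over $j$ gives the result.
\end{proof}

It follows that $Y$ carries a good deal of unconditional structure.

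\begin{proposition}\label{ufdd}
There are finite rank operators $T_k$ on $Y$ such that $\sum_kT_ky$ converges
unconditionally to $y$ for every $y\in Y$. Consequently $Y$ is isomorphic to a
complemented subspace of a space with an unconditional finite dimensional
decomposition.
\end{proposition}

\begin{proof}
Let $\theta_0=0$, and for $k\ge1$ let $\theta_k=\theta_{4^{k+1},2^k}$ and
$T_k=M_{\theta_k}-M_{\theta_{k-1}}$. The functions $\theta_k$ increase with
$k$, so $|\sum_{k\le r}\pm(\theta_k-\theta_{k-1})|\le1$ for all $r$ and all
signs. Lemma~\ref{ramp} yields
$\norm{\sum_{k\le r}\pm T_k}\le1+12\sum_k2^{-k}=13$. For $y$ in the linear span
of $(y_n)$, the series $\sum_k T_ky$ is a finite sum equal to $y$. The first
assertion follows by density.

The second follows as in \cite{PW}. Let $Z$ be the space of sequences $(z_k)$
with $z_k\in T_kY$ and $\sum z_k$ unconditionally convergent, normed by
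$\sup_{r,\pm}\norm{\sum_{k\le r}\pm z_k}$. The spaces $T_kY$ form an
unconditional decomposition of $Z$, and $(z_k)\mapsto\sum z_k$ is a bounded
left inverse of the bounded map $y\mapsto(T_ky)$.
\end{proof}

\section{The operators on $Y$ are locally scalar}

For $T\in\B(Y)$ we write $T_{m,n}=(Ty_n)(m)$. In this section we prove the
following.

\begin{proposition}\label{diag}
Let $S,T\in\B(Y)$. As $n\to\infty$,
\begin{enumerate}
\item[(1)] $T_{n+d,n}\to0$ for each integer $d\ne0$;
\item[(2)] $T_{n+1,n+1}-T_{n,n}\to0$;
\item[(3)] $(ST)_{n,n}-S_{n,n}T_{n,n}\to0$.
\end{enumerate}
\end{proposition}

The idea for (1) and (2) is this. Suppose that one of the forms $y(n)$ and
$y(n)-y(n+1)$ vanishes on a vector $z$ located near $n$, but is not small on
$Tz$. Then there are arbitrarily high levels $j$ which are present in $Tz$ and
absent from $z$. The lower levels of $z$ lie on one side of the missing
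coordinate. The higher levels lie on the other side and have much smaller
weights. Lemma~\ref{ramsey}(ii) does not allow this to happen for infinitely
many $n$. For (3), we show that the part of $Ty_n$ which is far from $n$ cannot
be returned to the position $n$ by $S$.

We first introduce a convenient way of comparing sequences.

\begin{definition}
Let $a=(a_k)$ and $b=(b_k)$ be weakly null sequences in $X$. We write
$a\lesssim b$ if every infinite subset of $\N$ has an infinite subset $M$ such
that, for some constant $C$ and all $(c_k)\in c_{00}$,
\begin{equation}\label{dom}
\Norm{\sum_{k\in M}c_ka_k}\le
C\Big(\Norm{\sum_{k\in M}c_kb_k}+\max_{k\in M}|c_k|\Big).
\end{equation}
\end{definition}

The relation $\lesssim$ is reflexive and transitive, and it is preserved when
both sequences are restricted to the same subsequence. For fixed $b$, the
sequences $a\lesssim b$ form a linear space. This space contains all norm null
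sequences, because they have absolutely summable subsequences. If $b$ lies in
$Y$ and $T\in\B(Y)$, then $(Tb_k)\lesssim b$. We use these facts without
further comment. We also use repeatedly that a weakly null sequence has a
subsequence $(b_k)$ with $\sum_k\norm{b_k-E_kb_k}<\infty$ for suitable finite
intervals $E_1<E_2<\cdots$.

A sequence of ramps $(\theta_{t_k,L_k})$ with $t_k\to\infty$ is called
\emph{slow} if $L_k\to\infty$ and $L_k/t_k\to0$. Two sequences $a,b$ in $Y$
are called \emph{separated} if, possibly after interchanging them, there are
numbers $s_k,s_k'$ such that $s'_k-s_k\to\infty$ and
\[
a_k(n)=0\ \text{ for } n>s_k,\qquad b_k(n)=0\ \text{ for } n<s'_k .
\]

\begin{lemma}\label{calc}
Let $a$ and $b$ be weakly null sequences in $Y$.
\begin{enumerate}
\item[(a)] If $(\theta_k)$ is a slow sequence of ramps, then
$(M_{\theta_k}b_k)$ is weakly null and $(M_{\theta_k}b_k)\lesssim b$.
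\item[(b)] If $a$ and $b$ are separated and $a\lesssim b\lesssim a$, then both
are norm null.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By Lemma~\ref{ramp} we may replace $M_{\theta_k}$ by $D_{\theta_k}$. The
sequence $(D_{\theta_k}b_k)$ is bounded and coordinatewise null. For successive
intervals $E_k$, unconditionality gives
$\norm{\sum c_kD_{\theta_k}E_kb_k}\le\norm{\sum c_kE_kb_k}$. Thus \eqref{dom}
holds along any subsequence for which $\sum\norm{b_k-E_kb_k}<\infty$.

(b) Write $s_k=t_k-L_k$ and $s'_k=t_k+L_k$, where we may assume $L_k\ge1$. The
set $H_k=\{(n,j)\in\J:h(n,j)\le t_k\}$ is an initial segment of the indices of
the basis of $X$. By \eqref{coord}, if $(n,j)\in\supp a_k\setminus H_k$ then
$t_k-j^2<n\le t_k-L_k$. If $(n,j)\in\supp b_k\cap H_k$ then
$t_k+L_k-1\le n\le t_k+j^2$. In both cases $j^2\ge L_k-1$, and at most $j^2+1$
values of $n$ are possible for each $j$. Hence
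\[
\norm{a_k-H_ka_k}+\norm{H_kb_k}\le
2\big(\norm{a_k}+\norm{b_k}\big)\sum_{j^2\ge L_k-1}\frac{j^2+1}{j!}
\longrightarrow0 .
\]

Suppose that $\norm{a_k}+\norm{b_k}$ is bounded away from zero along a
subsequence. Along a further subsequence there are successive finite intervals
$E_k$ such that the vectors
\[
a'_k=E_kH_ka_k,\qquad b'_k=E_k(b_k-H_kb_k)
\]
satisfy $\sum(\norm{a_k-a'_k}+\norm{b_k-b'_k})<\infty$. We may also assume that
\eqref{dom} holds in both directions for $a$ and $b$, and hence for $a'$ and
$b'$. If one of $a'$, $b'$ had a norm null subsequence, the other would have a
subsequence equivalent to the unit vector basis of $c_0$, which is impossible.
So both are eventually bounded away from zero, and the term $\max|c_k|$ in
\eqref{dom} can be absorbed. A tail of $a'_1,b'_1,a'_2,b'_2,\ldots$ is then a
block basis violating Casazza's criterion.
\end{proof}

The weights and the heights in the definition of $Y$ were chosen to make the
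next lemma work.

\begin{lemma}\label{rigid}
Let $d\in\N$ and $\tau\in\{0,1\}$, and let $\xi=(\xi_i)_{|i|\le d}$ be a nonzero
family of scalars with $\xi_0=\tau\xi_1$. Let $n_k\to\infty$ and
$z_k=\sum_{|i|\le d}\xi_iy_{n_k+i}$. If $a$ is a weakly null sequence in $Y$
with $a\lesssim(z_k)$, then
\[
a_k(n_k)-\tau a_k(n_k+1)\to0 .
\]
\end{lemma}

\begin{proof}
Suppose not. The vectors $z_k$ are bounded and bounded away from zero, and
their finite supports tend to infinity. Passing to a subsequence, we obtain
$\eta>0$ and $C<\infty$ with the following properties:
\begin{itemize}
\item $|a_k(n_k)-\tau a_k(n_k+1)|\ge\eta$ for all $k$;
\item $(z_k)$ is a block basis, and $\norm{\sum c_ka_k}\le C\norm{\sum c_kz_k}$
for all $(c_k)\in c_{00}$;
\item $\sum\norm{a_k-E_ka_k}<\infty$ for some successive intervals $E_k$;
\item all the $n_k$ lie in one residue class $A$ modulo $d+2$.
\end{itemize}
Now take any $j\ge d+2$ with $(A_j,\tau_j)=(A,\tau)$. After discarding finitely
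many $k$, we have $(n_k,j)\in\J$ for all $k$ and
$\sum\norm{a_k-E_ka_k}\le\eta/(4\,j!)$. By \eqref{coord},
$|e^*_{n_k,j}(E_ka_k)|\ge3\eta/(4\,j!)$. Unconditionality then gives
\begin{equation}\label{lower}
C\Norm{\sum_k c_kz_k}\ge\Norm{\sum_k c_kE_ka_k}-\frac{\eta}{4\,j!}\max_k|c_k|
\ge\frac{\eta}{2\,j!}\Norm{\sum_k c_ke_{n_k,j}} .
\end{equation}

Every $(n,l)\in\supp z_k$ satisfies $n_k-d-1\le n\le n_k+d$. The only element
of $A_j$ in this interval is $n_k$, and
$e^*_{n_k,j}(z_k)=(\xi_0-\tau\xi_1)/j!=0$. So $z_k$ has no nonzero coordinate
of level $j$. Write $z_k=u_k+v_k$, where $u_k$ contains the levels $l<j$ and
$v_k$ the levels $l>j$. For $(n,l)\in\supp z_k$ the number
\[
\sigma\big(h(n,l)-h(n_k,j)\big)=\sigma(n-n_k)+l^2-j^2
\]
has the sign of $l-j$, because $|l^2-j^2|\ge2j-1>d+1$. Therefore
\[
\supp u_k\prec\pi(n_k,j)\prec\supp v_k .
\]
Moreover $\#\supp u_k\le j(2d+2)$, $\norm{u_k}\le\norm{z_k}$, and
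\[
\norm{v_k}_1\le2\norm\xi_1\sum_{l>j}\frac1{l!}\le\frac{2\norm\xi_1}{j\cdot j!}.
\]
Lemma~\ref{ramsey}(ii) and \eqref{lower} now give
$8C\norm\xi_1/(\eta j)\ge1$. This is a contradiction, since $C$ and $\eta$ were
fixed before $j$, and $j$ can be taken arbitrarily large.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{diag}]
Let $n_k\to\infty$ and let $a$ be a weakly null sequence in $Y$ with
$a\lesssim(y_{n_k})$. Lemma~\ref{rigid}, applied at the points $n_k+d$ with
$\tau=0$, shows that
\begin{equation}\label{near}
a_k(n_k+d)\to0\qquad\text{for each integer } d\neq0 .
\end{equation}
Taking $a_k=Ty_{n_k}$ we obtain (1). The same lemma with $\tau=1$, applied to
the vectors $y_n+y_{n+1}$ and their images under $T$, gives
\[
T_{n,n}+T_{n,n+1}-T_{n+1,n}-T_{n+1,n+1}\to0 .
\]
Together with (1) this proves (2).

For (3), write $y=(y_{n_k})$. We need the following fact.

\smallskip
\emph{Claim.} Let $a$ be a weakly null sequence in $Y$ with $a\lesssim y$ and
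$a_k(n_k)\to\kappa$. Then $\kappa y\lesssim a$. Moreover there are sequences
$a',a''\lesssim a$ in $Y$, each separated from $y$, such that
$\norm{a_k-\kappa y_{n_k}-a'_k-a''_k}\to0$.

\smallskip
Indeed, by \eqref{near} we can let $L_k\to\infty$ so slowly that $L_k/n_k\to0$
and $\sum_{0<|d|\le2L_k}|a_k(n_k+d)|\to0$. The ramps
$\alpha_k=\theta_{n_k-2L_k,L_k}$ and $\omega_k=\theta_{n_k+L_k,L_k}$ form slow
sequences, and
\[
\norm{(M_{\omega_k}-M_{\alpha_k})a_k-\kappa y_{n_k}}\to0 .
\]
Put $a'_k=M_{\alpha_k}a_k$ and $a''_k=a_k-M_{\omega_k}a_k$. The Claim follows
from Lemma~\ref{calc}(a).

If (3) fails, choose $(n_k)$ such that $T_{n_k,n_k}\to\lambda$,
$S_{n_k,n_k}\to\mu$ and $(ST)_{n_k,n_k}\to\nu\ne\lambda\mu$. Apply the Claim to
$a=(Ty_{n_k})$. We get
\[
(Sa'_k)(n_k)+(Sa''_k)(n_k)\to\nu-\lambda\mu\ne0 .
\]
After passing to a subsequence, one of $a'$, $a''$, which we call $b$,
satisfies $(Sb_k)(n_k)\to\kappa\ne0$. Since
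$(Sb_k)\lesssim b\lesssim a\lesssim y$, the Claim also applies to $(Sb_k)$ and
gives $y\lesssim(Sb_k)$. Thus $y\lesssim b\lesssim y$. As $b$ and $y$ are
separated and $\norm{y_{n_k}}\ge1$, this contradicts Lemma~\ref{calc}(b).
\end{proof}

\section{The space $Y$ is indecomposable}

Proposition~\ref{diag} concerns only the entries near the diagonal. By itself
it does not exclude a projection onto a subspace spanned by long averages of
the basis. We first deal with such projections. We then derive the main
results, and finally we prove Lemma~\ref{ramsey}.

\medskip
\noindent\textbf{Projections with vanishing diagonal.}

\begin{proposition}\label{finite}
If $P\in\B(Y)$ is a projection and $P_{n,n}\to0$, then $P$ has finite rank.
\end{proposition}

We shall move a ramp continuously to infinity and compress the corresponding
multiplier to the range of $P$. This gives a path of finite rank operators
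converging pointwise to the identity. If the range were infinite dimensional,
then approximate eigenvalues would keep appearing away from $0$ and $1$. But
$P$ recovers an approximate eigenvector both from its part to the left of the
ramp and from its part to the right. These two parts would then contradict
Lemma~\ref{calc}(b).

\begin{proof}
By the hypothesis and Proposition~\ref{diag}(1), $P_{n+d,n}\to0$ for every
integer $d$. Hence a continuous function $L(t)\ge1$ which tends to infinity
slowly enough satisfies $L(t)/t\to0$ and
\[
\eta(t):=\sum_{m,n\in[t-3L(t),\,t+3L(t)]}|P_{m,n}|\longrightarrow0
\qquad(t\to\infty).
\]
If $\beta:\N\to[0,1]$ is supported in $[t-3L(t),t+3L(t)]$, then
\begin{equation}\label{local}
\norm{M_\beta PM_\beta}\le6\eta(t),
\end{equation}
because $M_\beta PM_\beta y=\sum_{m,n}\beta(m)P_{m,n}\beta(n)y(n)y_m$.

Let $R=PY$ and $\varphi_t=\theta_{t,L(t)}$, and define $B_t\in\B(R)$ by
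$B_tz=PM_{\varphi_t}z$. The operators $B_t$ have finite rank and depend
continuously on $t$ in the operator norm. By Lemma~\ref{ramp} the operators
$M_{\varphi_t}$ are uniformly bounded for large $t$. Each $y_n$ is eventually
fixed by them, so $B_tz\to z$ for all $z\in R$. Let
$\Gamma=\{\lambda\in\mathbb C:|\lambda-1|=1/2\}$.

\smallskip
\textit{Step 1. There are $t_0$ and $c>0$ such that}
\begin{equation}\label{stable}
\norm{(\lambda-B_t)z}\ge c\norm z
\qquad\text{for all } t\ge t_0,\ \lambda\in\Gamma,\ z\in R .
\end{equation}
Otherwise, by compactness of $\Gamma$, there are $\lambda\in\Gamma$,
$t_k\to\infty$ and unit vectors $z_k\in R$ such that
\begin{equation}\label{eigen}
\lambda z_k=PM_{\varphi_{t_k}}z_k+o(1).
\end{equation}
Here and below $o(1)$ denotes a norm null sequence. By reflexivity we may
assume that $z_k\to z\in R$ weakly. Looking at coordinates, we see that
$M_{\varphi_{t_k}}z_k\to z$ weakly as well. So $\lambda z=Pz=z$, and $z=0$.
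Thus $(z_k)$ is weakly null.

Write $L_k=L(t_k)$, and place a ramp on each side of $\varphi_{t_k}$ by setting
$\alpha_k=\theta_{t_k-2L_k,L_k}$ and $\omega_k=\theta_{t_k+2L_k,L_k}$. All
three sequences of ramps are slow. Put
\[
u_k=M_{\alpha_k}z_k,\quad w_k=z_k-M_{\omega_k}z_k,\quad
\beta_k=\varphi_{t_k}-\alpha_k,\quad\gamma_k=\omega_k-\varphi_{t_k}.
\]
Since $Pz_k=z_k$, relation \eqref{eigen} can be written in the two forms
\begin{align}
\lambda z_k&=Pu_k+PM_{\beta_k}z_k+o(1),\label{left}\\
(1-\lambda)z_k&=Pw_k+PM_{\gamma_k}z_k+o(1).\label{right}
\end{align}
Apply $M_{\beta_k}$ to \eqref{left}. By \eqref{local},
$\lambda M_{\beta_k}z_k=M_{\beta_k}Pu_k+o(1)$. We substitute this back into
\eqref{left}, and we treat \eqref{right} in the same way with $\gamma_k$. The
result is
\begin{align}
z_k&=\lambda^{-1}Pu_k+\lambda^{-2}PM_{\beta_k}Pu_k+o(1),\label{left2}\\
z_k&=(1-\lambda)^{-1}Pw_k+(1-\lambda)^{-2}PM_{\gamma_k}Pw_k+o(1).\notag
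\end{align}
By Lemma~\ref{calc}(a), these formulas give $(z_k)\lesssim(u_k)$ and
$(z_k)\lesssim(w_k)$. The same lemma gives $(u_k)\lesssim(z_k)$ and
$(w_k)\lesssim(z_k)$. Hence $(u_k)\lesssim(w_k)\lesssim(u_k)$. These two
sequences are separated, since $u_k(n)=0$ for $n\ge t_k-L_k$ and $w_k(n)=0$ for
$n\le t_k+2L_k$. Lemma~\ref{calc}(b) yields $\norm{u_k}\to0$. Then
$\norm{z_k}\to0$ by \eqref{left2}, a contradiction.

\smallskip
\textit{Step 2. The space $R$ is finite dimensional.}
Let $t\ge t_0$ and $\lambda\in\Gamma$. As $\lambda\neq0$ and $B_t$ has finite
rank, \eqref{stable} shows that $\lambda-B_t$ is invertible, with inverse of
norm at most $1/c$. Consider the Riesz projections
\[
\Pi_t=\frac1{2\pi i}\int_\Gamma(\lambda-B_t)^{-1}\,d\lambda,\qquad t\ge t_0 .
\]
They have finite rank, because $\Gamma$ does not enclose $0$. They depend
continuously on $t$ in norm, so they all have the same rank $r$. For $z\in R$,
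\[
(\lambda-B_t)^{-1}z-\frac z{\lambda-1}
=\frac{(\lambda-B_t)^{-1}(B_tz-z)}{\lambda-1}\longrightarrow0
\qquad(t\to\infty)
\]
uniformly on $\Gamma$. Therefore $\Pi_tz\to z$. If $R$ contained $r+1$ linearly
independent vectors, their images under $\Pi_t$ would be linearly independent
for large $t$. So $\dim R\le r$.
\end{proof}

\medskip
\noindent\textbf{The main results.}

\begin{proposition}\label{indec}
The space $Y$ is indecomposable.
\end{proposition}

\begin{proof}
Let $P\in\B(Y)$ be a projection. By Proposition~\ref{diag}(3), the distance
from $P_{n,n}$ to $\{0,1\}$ tends to zero. By Proposition~\ref{diag}(2), the
sequence $(P_{n,n})$ therefore converges to $0$ or to $1$. By
Proposition~\ref{finite}, one of $P$ and $I-P$ has finite rank.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Let $Z$ be a subspace of a space with a basis satisfying Casazza's criterion.
If $Z$ has an H.I. subspace, we take the span of any basic sequence in it.
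Otherwise $Z$ contains an unconditional basic sequence, by Gowers' dichotomy.
By the usual perturbation argument, this sequence has a normalized block basis
$(e_i)$ which is equivalent to a block basis of the given basis. Then $(e_i)$
is unconditional and satisfies Casazza's criterion. We renorm $X=[e_i]$ so that
$(e_i)$ is normalized and $1$-unconditional. For complex scalars,
Lemma~\ref{ramp} and Proposition~\ref{indec} finish the proof.

For real scalars, norm the complexification $X_{\mathbb C}$ by
$\norm{\sum c_ie_i}=\norm{\sum|c_i|e_i}$. Each block basis $(x_n)$ in
$X_{\mathbb C}$ is equivalent to the real block basis $(|x_n|)$ of
coordinatewise moduli. So the criterion holds in $X_{\mathbb C}$, and we can
construct $Y$ there. The vectors $y_n$ have real coordinates. They form a basis
of their closed real span $Y_{\mathbb R}\subset X$, whose complexification is
$Y$. A decomposition of $Y_{\mathbb R}$ into two infinite dimensional summands
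would complexify to such a decomposition of $Y$. Hence $Y_{\mathbb R}$ is
indecomposable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
We use the fourth dichotomy of Ferenczi and Rosendal
\cite[Theorem 1.4 and the paragraph following it]{FR1}: every infinite
dimensional Banach space has a subspace with a basis which is tight by range or
sequentially minimal. Suppose that the given space has no indecomposable
subspace. A basis which is tight by range satisfies Casazza's criterion, so
Theorem~\ref{B} excludes the first case. We thus have a sequentially minimal
basic sequence. Its span has no H.I. subspace, so by Gowers' dichotomy it has
an unconditional block basis. Sequential minimality passes to block bases.
\end{proof}

\begin{corollary}
Every infinite dimensional Banach space contains an indecomposable subspace or
a subspace isomorphic to $Z\oplus Z$, for some infinite dimensional space $Z$
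with an unconditional basis.
\end{corollary}

\begin{proof}
A space with no indecomposable subspace contains an unconditional basic
sequence. By Theorem~\ref{B}, this sequence has a block basis $(x_n)$ with
$(x_{2n-1})$ equivalent to $(x_{2n})$. Take $Z=[x_{2n}]$.
\end{proof}

\begin{corollary}
Every subspace of Gowers' space $G_u$ contains a reflexive, unconditionally
saturated, indecomposable space with a basis, which is isomorphic to a
complemented subspace of a space with an unconditional finite dimensional
decomposition.
\end{corollary}

\begin{proof}
The basis of $G_u$ is unconditional and satisfies Casazza's criterion
\cite{G1}. So $G_u$ is reflexive and unconditionally saturated, and the proof
of Theorem~\ref{B} produces a space of the form $Y$ or $Y_{\mathbb R}$. The
proof of Proposition~\ref{ufdd} applies to both, since the operators $T_k$
preserve $Y_{\mathbb R}$.
\end{proof}

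\begin{remark}
(a) Unlike the space of \cite{AM}, $Y$ has operators which are not strictly
singular perturbations of scalars. In the notation of Proposition~\ref{ufdd},
the operator $\sum_kT_{2k}$ fixes infinitely many of the $y_n$ and annihilates
infinitely many others.

(b) We do not claim that the two alternatives of Theorem~\ref{A} exclude each
other. A space has no indecomposable subspace if it is \emph{subprojective},
that is, if each subspace contains a further subspace complemented in the whole
space. This holds for $c_0$, $\ell_p$ and Tsirelson's space \cite{LT,CS}. We do
not know whether every space without indecomposable subspaces has a
subprojective subspace.
\end{remark}

\medskip
\noindent\textbf{The choice of the subsequence.}
We use the theorem of Galvin and Prikry \cite{GP}: if $\mathcal A$ is a Borel
family of infinite subsets of $\N$, then every infinite set has an infinite
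subset $N$ such that either all infinite subsets of $N$ belong to $\mathcal A$,
or none does.

\begin{proof}[Proof of Lemma~\ref{ramsey}]
By the theorem of Brunel and Sucheston \cite{BS}, a subsequence of $(e_i)$
generates a spreading model, and a further subsequence satisfies (i). Property
(i) is inherited by subsequences, so it remains to arrange (ii).

Given a sign $\sigma$ and $m\in\N$, an \emph{$m$-configuration} is a sequence
$s=(O_k,p_k)_{k\ge1}$ such that $O_k\subset\N$ has $m$ elements,
$O_k\prec p_k$, and the sets $O_k\cup\{p_k\}$ are successive in the usual order.
For $K\in\N$, let $\rho_K(s)$ be the least $r$ for which some scalars satisfy
\[
\Norm{\sum_{k=1}^rc_ke_{p_k}}>K\Norm{\sum_{k=1}^rc_k\one_{O_k}},
\]
and let $\rho_K(s)=\infty$ if there is no such $r$. A tail of a configuration
is always reindexed to start from $1$ when $\rho_K$ is computed. We call $s$
\emph{bounded} if $\rho_K(s)=\infty$ for some $K$. Boundedness is unaffected by
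deleting finitely many terms.

\smallskip
\textit{Step 1. There are a sign $\sigma$ and an infinite set $N$ such that,
for every $m$, no $m$-configuration contained in $N$ is bounded.}

For fixed $\sigma$ and $m$, each infinite subset of $\N$ is the union of exactly
one $m$-configuration, and the bounded ones form an $F_\sigma$ family. Apply
the Galvin--Prikry theorem successively to all pairs $(\sigma,m)$ and
diagonalize. We get an infinite set $N$ such that, for each pair, the
configurations in $N$ are all bounded or all unbounded.

Suppose that for each of the two signs $\sigma$ there is an $m_\sigma$ for
which they are all bounded. Let $F_1<F_2<\cdots$ be subsets of $N$ with
$m=\max(m_1,m_{-1})$ elements, and let $f_{k,i}$ be the $i$-th element of
$F_k$. Using $\sigma=1$, we see that for each $i\le m$ the sequence
$(e_{f_{2k,i}})_k$ is dominated, in the usual sense, by $(\one_{F_{2k-1}})_k$.
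Summing over $i$, the same is true of $(\one_{F_{2k}})_k$. Using $\sigma=-1$ we
get the reverse domination. This contradicts Casazza's criterion. We fix
$\sigma$ and $N$ as in the statement of the step.

\smallskip
\textit{Step 2. Comparison of neighbouring configurations.}

Fix $m$ and $K$. An \emph{extended configuration} is a sequence
$(O_k,p_k,q_k)_{k\ge1}$ such that $\#O_k=m$, $O_k\prec p_k\prec q_k$, and the
sets $O_k\cup\{p_k,q_k\}$ are successive. We call it \emph{$(m,K)$-good} if
\begin{equation}\label{good}
\rho_K\big((O_k,q_k)_{k\ge2}\big)\ge\rho_K\big((O_k,p_k)_{k\ge1}\big).
\end{equation}
Extended configurations also correspond bijectively to infinite sets, and
\eqref{good} is a Borel condition. So every infinite subset of $N$ has an
infinite subset $N'$ in which all extended configurations are good, or none is.

Assume that none is. Cut $N'$ into successive finite sets, the $k$-th of which
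has $m+k+1$ elements, and list the $k$-th set as
\[
O_k\prec p_k^1\prec\cdots\prec p_k^{k+1},\qquad\#O_k=m .
\]
By Step 1, the numbers $r_i=\rho_K\big((O_k,p^i_k)_{k\ge i}\big)$ are positive
integers. The extended configuration $(O_k,p_k^i,p_k^{i+1})_{k\ge i}$ is not
good, which means that $r_{i+1}<r_i$. This cannot hold for every $i$. Hence all
extended configurations in $N'$ are good.

Diagonalizing over $(m,K)$, we obtain an infinite set $N''\subset N$ such that,
for each $m$ and $K$, all extended configurations in some tail of $N''$ are
$(m,K)$-good. The required subsequence is $(e_i)_{i\in N''}$. We relabel it so
that $N''=\N$.

\smallskip
\textit{Step 3. Verification of} (ii).

Let $p_k,u_k,v_k,\delta$ and $C$ be as in (ii). Choose $m\ge1$ and $B$ with
$\#\supp u_k\le m$ and $\norm{u_k}\le B$ for all $k$, and fix $K\in\N$. The
hypotheses of (ii) pass to subsequences. We may therefore assume that there are
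successive finite intervals $G_k$, lying in the tail associated with $(m,K)$,
such that $G_k$ contains $\supp u_k$, $\supp v_k$ and $[p_k-m,p_k+m]$. Choose
$O_k\subset G_k$ with $m$ elements and $\supp u_k\subset O_k\prec p_k$. The set
$Q_k=\{q\in G_k:p_k\prec q\}$ is nonempty and contains $\supp v_k$.

By Step 1, $r=\rho_K\big((O_k,p_k)_{k\ge1}\big)$ is finite. Choose
$c_1,\ldots,c_r$ with
\[
\Norm{\sum_{k=1}^rc_ke_{p_k}}=1,\qquad
\Norm{\sum_{k=1}^rc_k\one_{O_k}}<\frac1K .
\]
Let $q_k\in Q_k$ be arbitrary. The indices $2,\ldots,r$ are the first $r-1$
indices of the configuration $(O_k,q_k)_{k\ge2}$. So \eqref{good} gives
\[
\Norm{\sum_{k=1}^rc_ke_{q_k}}\le|c_1|+K\Norm{\sum_{k=2}^rc_k\one_{O_k}}\le2 .
\]
The scalars $c_k$ do not depend on the choice of the $q_k$, and each $v_k$
belongs to $\delta$ times the absolutely convex hull of $\{e_q:q\in Q_k\}$.
Convexity and unconditionality therefore give
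$\norm{\sum_{k\le r}c_kv_k}\le2\delta$. Unconditionality also gives
$\norm{\sum_{k\le r}c_ku_k}\le B/K$. By the hypothesis of (ii),
\[
1\le C\Big(\frac BK+2\delta\Big).
\]
Since $K$ was arbitrary, $2C\delta\ge1$.
\end{proof}

\end{document}
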